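\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\ls}{\lesssim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\init}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
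\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1} (#2).}

\title{The Time Scale of Nonlinear Phase Mixing in the Einstein--Vlasov System near Schwarzschild Spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric solutions of the Einstein--Vlasov system in which matter of size $\e$ moves on bound orbits around a Schwarzschild black hole. For data of finite regularity, Eo proved phase mixing up to time $\e^{-1}(\log 1/\e)^{-2}$. With the same regularity we reach time $c\,\e^{-1}(\log 1/\e)^{2}$. The matter may occupy any compact set of bound orbits that avoids a closed set of measure zero. Conversely, for every $n$ we construct data of size $\e$ in $C^n$ for which a chain of echoes destroys the decay before time $\e^{-1}(\log 1/\e)^{\mathfrak b(n)}$. The time scale of these estimates is therefore $\e^{-1}$ up to a positive power of the logarithm, and they do not extend to all times under smallness in any $C^n$.
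\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Einstein--Vlasov system}
The Einstein--Vlasov system couples a spacetime metric to a density $f\ge0$ of freely falling particles of unit mass. Near a Schwarzschild black hole, particles on bound orbits neither escape nor fall in, and there are static solutions arbitrarily close to Schwarzschild \cite{Rei94}. One can only hope that the time derivatives of the metric decay, by phase mixing. Eo \cite{Eo26} proved such decay on a long time interval. We ask how long it lasts.

\subsection{Gauge choice}
We use the gauge of \cite{Eo26}, which builds on \cite{Ren97}. The metric is
\[
-\alpha^2ds^2+A^2\big[(dR+\beta\,ds)^2+R^2g_{\mathbb S^2}\big],\qquad R\ge m/4,
\]
and all slices have the same mean curvature $\Psi(R)$. Put $u=(\alpha,A,\beta)$. The background $(u_0,\Psi_0)$ is Schwarzschild of mass $m$ in the smooth, stationary, horizon-penetrating slicing of \cite[\S1.4]{Eo26}. Where the areal radius $r=A_0R$ is at least $3m$,
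\[
u_0=\Big(\frac{2R-m}{2R+m},\Big(1+\frac m{2R}\Big)^2,0\Big),\qquad \Psi_0=0 .
\]
Let $x=(R,p,\ell)$, where $p$ is the momentum conjugate to $R$ and $\ell$ is the squared angular momentum. (In \cite{Eo26} the variable is $w=p/A$.) Set
\[
\cE=\Big(1+\frac{p^2}{A^2}+\frac{\ell}{A^2R^2}\Big)^{1/2},\qquad
(\rho,\tr T,\jmath,S_R)=\frac{\pi}{R^2A^3}\int\Big(\cE,-\frac1\cE,\frac pA,\frac{p^2}{A^2\cE}\Big)f\,dp\,d\ell .
\]
With $\{f,h\}=\rd_Rf\,\rd_ph-\rd_pf\,\rd_Rh$, the Vlasov equation is
\begin{equation}\label{V}
\rd_sf+\{f,h(x,u)\}=0,\qquad h(x,u)=\alpha\cE-\beta p .
\end{equation}
On each slice the metric solves
\begin{align*}
(R^2(\sqrt A)')'&=-\tfrac18A^{5/2}R^2\big(16\pi\rho+\tfrac32K^2-K\Psi-\tfrac12\Psi^2\big),\\
\alpha''+\Big(\frac2R+\frac{A'}A\Big)\alpha'&=\alpha A^2\big(4\pi\tr T+8\pi\rho+\tfrac32K^2-K\Psi+\tfrac12\Psi^2\big)+A^2\beta\Psi',\\
(A^3R^3K)'&=8\pi A^4R^3\jmath+A^2R^2(AR\Psi)',\qquad \beta'-\beta/R=\tfrac12\alpha(3K-\Psi).
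\end{align*}
We fix a radius $R_\out$ beyond all orbits under consideration and assume $\Psi=\Psi_0$ for $R\ge R_\out$. Eliminating $K$ gives
\begin{equation}\label{E}
u''=G(R,u,u',\Psi,\Psi')+\int W(x,u)f\,dp\,d\ell,\qquad u=u_0\ \text{ for }R\ge R_\out,
\end{equation}
where $G$ is smooth and $W=4\pi^2R^{-2}A^{-3}\big(\alpha A^2(2\cE-\cE^{-1}),-A^3\cE,3\alpha p\big)$. The free data are $f_\init$ and $\Psi$; the initial metric is then given by \eqref{E}.

\subsection{Bound orbits}
Let $V_0=(1-2m/r)(1+\ell/r^2)$. For $\ell>12m^2$ it has a local minimum $V_{\min}(\ell)$ and a local maximum $V_{\max}(\ell)$. The non-circular bound orbits of Schwarzschild are labeled by energy and angular momentum in
\[
\fO=\{I=(E,\ell):\ \ell>12m^2,\ V_{\min}(\ell)<E^2<\min(1,V_{\max}(\ell))\}.
\]
They lie in $r>4m$. Let $\Om_0(I)$ be the radial frequency, which we also regard as a function of $x$. We call an orbit \emph{nondegenerate} if $(\rd_p\Om_0,\rd_\ell\Om_0)\ne0$ at each of its points. This says that the phase $\Om_0$ is nowhere stationary in the velocity integrals. The set $\fO_{\rm nd}$ of such orbits is open and has full measure in $\fO$ (Lemma~\ref{lem:generic}). For $\fK\subset\fO$, let $\mathcal S(\fK)$ be the union of the corresponding orbits.

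\subsection{Nonlinear stability statement}

\begin{thm}\label{thm:main}
Let $N\ge6$ and let $\fK\subset\fO_{\rm nd}$ be compact. There are $\e_0,c,C>0$, depending only on the background, $R_\out$, $N$ and $\fK$, with the following property. Suppose that $f_\init\ge0$ is supported in $\mathcal S(\fK)$ and
\[
\|f_\init\|_{C^{N+1}}+\|\Psi-\Psi_0\|_{C^{N+2}}\le\e<\e_0 .
\]
Then the solution exists for $0\le s\le T_f:=c\,\e^{-1}(\log1/\e)^2$, and on this interval:
\begin{enumerate}
\item \textup{(Growth of $f$)} $\|f(s)\|_{C^i}\le C\e\jap s^i$ for $i\le N$.
\item \textup{(Action angle variables)} Let $(\theta,E,\ell)$ and $\Om$ be the variables and the frequency of the Hamiltonian $h(\cdot,u(T_f))$, and let $Z=\Om_\ell\rd_E-\Om_E\rd_\ell$. Then
\[
|\rd_\theta^{i_1}\rd_E^{i_2}Z^{i_3}f|\le C\e\jap s^{i_2},\qquad i_1+i_2+i_3\le N.
\]
\item \textup{(Decay of the densities)} $\|\rd_s(\rho,\tr T,\jmath,S_R)\|_{C^i}\le C\e\jap s^{-N-\frac15+i}$ for $i\le N-1$.
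\item \textup{(Decay of the metric)} $\|\rd_su\|_{C^i}\le C\e\jap s^{-N-\frac15+(i-2)_+}$ for $i\le N+1$.
\item \textup{(Closeness to Schwarzschild)} $\|u-u_0\|_{C^{N+2}}\le C\e$.
\end{enumerate}
\end{thm}

It is natural to ask whether this holds for all time, perhaps for data with more derivatives. It does not.

\begin{thm}\label{thm:echo}
Let $n\ge1$, and let $\fK\subset\fO_{\rm nd}$ be compact with nonempty interior. There is $\mathfrak b=\mathfrak b(n)$ such that, for all small $\e$, there is a smooth $f_\init\ge0$, supported in $\mathcal S(\fK)$, with $\|f_\init\|_{C^n}\le\e$ and the following property. The solution with data $(f_\init,\Psi_0)$ exists up to a time $s_*$ with
\[
\e^{-1}\le s_*\le\e^{-1}(\log1/\e)^{\mathfrak b},\qquad \|\rd_su(s_*)\|_{C^1}\ge s_*^{-4}.
\]
\end{thm}

\begin{rmk}[Comparison with \cite{Eo26}]
Theorem~1.4 of \cite{Eo26} assumes the same regularity and reaches time $\e^{-1}(\log1/\e)^{-2}$. It has the rate $N$ in place of $N+\frac15$, and one derivative fewer in (3) and (4). It also requires $\ell>16m^2$, $\rd_E\Om_0<0$, and $\rd_\ell\Om_0<0$ along each orbit. Such orbits are nondegenerate, so its data are covered by Theorem~\ref{thm:main}. In (2) we build $Z$ from the frequency of the solution rather than from $\Om_0$, since the difference matters once $\e s\gg1$.
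\end{rmk}

\begin{rmk}[What remains open]
The two theorems determine the time scale only up to the power of the logarithm. The size of the echoes suggests that the power $2$ is optimal, but our $\mathfrak b(n)$ is much larger. We do not treat circular or degenerate orbits, or Gevrey-small data.
\end{rmk}

\subsection{Ideas of proof}
\subsubsection{Size of the echoes}
The linearized metric solves a Volterra equation. We show that the part of its kernel with delay $d$, at time $t$, has norm $O(\e d^{1/2}+\e d^2/t)$. Hence perturbations grow by at most $e^{C\sqrt{\e t}}$. This is a small power of $1/\e$ when $t\le T_f$.

\subsubsection{The scaling vector field}
We commute with $S=t\rd_t-\Om\,\rd_\Om$, which acts on the metric as $t\rd_t$ plus a bounded multiple of $\rd_R$. For data of frequency at most $\lambda$, this shows that the metric varies slowly once $t\gg\lambda$. Since particles only produce the time frequencies $k\Om$, $k\in\mathbb Z$, a slowly varying metric must be almost static. General data are approximated by mollified data. The derivative to spare in $C^{N+1}$ pays for the growth of the echoes.

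\subsubsection{An echo chain}
For Theorem~\ref{thm:echo} we place a wave $\cos(\theta-t\Om)$ near a single orbit. It turns a pulse in the $l$-th harmonic at time $\tau$ into a pulse in harmonic $l-1$ at time $l\tau/(l-1)$. The coupling does not vanish, because
\begin{equation}\label{positive}
\rd_uh\cdot W=\frac{4\pi^2\alpha}{R^2A}\Big(1+\frac{3\ell}{A^2R^2}\Big)>0 .
\end{equation}
We follow the fastest chain, so that errors cannot overtake it.

\subsection{Related works}
The closest work is \cite{Eo26}. Its Newtonian predecessor is due to Chaturvedi--Luk \cite{CL24} and has the same time scale. From these papers we take the action angle variables defined at a future time, the field $Z$, and the device of trading $\rd_R$ for good derivatives inside velocity integrals. Related linear problems are studied in \cite{RS20,GRS22,HS25}.

On the torus, subexponential bounds for echoes go back to Mouhot--Villani \cite{MV11}; see also \cite{BMM16}. Bedrossian \cite{Bed21} constructed nonlinear echo chains in Sobolev spaces, using a small high-frequency perturbation of a mixed low-frequency wave. Our data follow this design, which is developed further in \cite{Zil20,ZZ26}. Lemma~\ref{lem:avg} is a velocity averaging lemma in the sense of \cite{GLPS88}. The dyadic splitting of retarded integrals is as in \cite{CK01}, and the approximation by mollified data is the method of Bona--Smith \cite{BS75}.

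\subsection{Outline of paper}
\textbf{Section~\ref{sec:setup}} introduces the coordinates, and \textbf{Section~\ref{sec:lin}} contains the linear estimates. The bootstrap is stated in \textbf{Section~\ref{sec:BA}} and carried out in \textbf{Sections~\ref{sec:f}} and \textbf{\ref{sec:metric}}. Theorem~\ref{thm:main} is proved in \textbf{Section~\ref{sec:cont}}, and Theorem~\ref{thm:echo} in \textbf{Section~\ref{sec:echo}}.

\section{Setup and Preliminaries}\label{sec:setup}

Until Section~\ref{sec:echo} we use the time $t=s+1$ and set
\[
\delta=\frac1{20N},\qquad \e_1=\e\log(1/\e).
\]
We append to $u$ four components whose second derivatives are $\rho,\tr T,\jmath,S_R$ and which vanish for $R\ge R_\out$. They do not enter $h$, and \eqref{V}--\eqref{E} keep their form. Part (3) of Theorem~\ref{thm:main} then follows from part (4).

Norms in $R$ are taken on $[m/4,R_\out]$, and $H^{-1}$ is the dual of $H^1$. Let $\cG$ be the inverse of $\rd_R^2-G_{u'}\rd_R-G_u$, with coefficients evaluated on the background and zero Cauchy data at $R_\out$. Its kernel is
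\begin{equation}\label{green}
\cG(R,R')=(R'-R)_+\cG_1(R,R'),\qquad \cG_1\text{ smooth},\quad \cG_1(R,R)=\mathrm{Id}.
\end{equation}
It maps $L^2\to H^2$ and $H^{-1}\to H^1$.

\subsection{Local existence}
Suppose that $|f|\ls\e$ and that $f$ is supported in a fixed compact set. The standard estimates for ODEs and transport equations give
\[
\|u-u_0\|_{C^{k+2}}\ls\|f\|_{C^k}+\|\Psi-\Psi_0\|_{C^{k+1}},\qquad
\frac d{dt}\|f\|_{C^k}\ls\|f\|_{C^k}+\|f\|_{C^1}\|u\|_{C^{k+1}} .
\]
The usual iteration then yields local existence and uniqueness for \eqref{V}--\eqref{E}, propagation of regularity, and smooth dependence on parameters. No sign of $f$ is needed. The solution continues as long as its support stays in the compact set.

If $\|f_\init\|_{C^k}+\|\Psi-\Psi_0\|_{C^{k+1}}\ls_k\e\lambda^{(k-N-1)_+}$ for all $k$, the same estimates and the equations give
\begin{equation}\label{local}
\|f\|_{C^k_{t,x}}+\sum_{i\le2}\|\rd_R^i(u-u_0)\|_{C^k_{t,R}}\ls_k\e\lambda^{(k-N-1)_+}\qquad\text{on }1\le t\le2 .
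\end{equation}

By \cite[Proposition~1.3]{Eo26}, small compactly supported data satisfying the constraints have a local development that solves the full Einstein--Vlasov system in this gauge. That development solves \eqref{V}--\eqref{E}. By uniqueness, restarting at each time, our solutions with $f\ge0$ solve the full system. This is the only result of \cite{Eo26} that we use.

\subsection{Period function}
\begin{lem}\label{lem:generic}
$\fO\setminus\fO_{\rm nd}$ is relatively closed and has measure zero.
\end{lem}
\begin{proof}
The turning radii $r_-<r_+$ are analytic coordinates on the connected set $\fO$, and $\Om_0$ is analytic. Where $p\ne0$, the pair $(E,\ell)$ is a coordinate system in the $(p,\ell)$-plane, so the condition there is $d\Om_0\ne0$. At a turning point $\rd_p\Om_0=0$, and $\rd_\ell$ moves the other turning point only. So nondegeneracy means that $\rd\Om_0/\rd r_-$ and $\rd\Om_0/\rd r_+$ are both nonzero. Neither vanishes identically, by Kepler's law: $a^{3/2}\Om_0(ar_-,ar_+)\to m^{1/2}(\frac{r_-+r_+}2)^{-3/2}$ as $a\to\infty$.
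\end{proof}

\subsection{Action angle variables}
Fix a compact neighborhood $\fK_1$ of $\fK$ and an open set $\mathcal U$ with $\fK_1\subset\mathcal U\Subset\fO_{\rm nd}$. A \emph{reference} is a time-independent $\bar u(R)$ that equals $u_0$ for $R\ge R_\out$ and is close to $u_0$ in $C^8$. Put $\bar h=h(\cdot,\bar u)$.

For $I=(E,\ell)\in\mathcal U$, the level set $\{\bar h=E\}$ contains a periodic orbit near the Schwarzschild one. Let $\Om(I)$ be its frequency. Let $X(\theta,I)$ be the point reached at time $\theta/\Om$ after the inner crossing of $\{p=0\}$, which is transversal. These maps are obtained by solving an ODE for a bounded time, by the implicit function theorem, and by composition. Each operation satisfies the standard tame estimates (see \cite{Ham82}), so
\begin{equation}\label{tame}
\|X\|_{C^k}+\|X^{-1}\|_{C^k}+\|\Om\|_{C^k}\ls_k1+\|\bar u\|_{C^{k+1}} .
\end{equation}
As $\bar u\to u_0$ they converge in $C^2$ to their Schwarzschild values, so nondegeneracy persists. Distribution functions will be supported in a fixed compact part of this chart. We tacitly cut off all weights outside a neighborhood of it.

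In the chart $dx=\Om^{-1}d\theta\,dI$. With $\varphi=h(\cdot,u)-\bar h$, equation \eqref{V} reads
\begin{equation}\label{V2}
\cL f+\{f,\varphi\}=0,\qquad \cL=\rd_t+\Om\rd_\theta .
\end{equation}
The free flow is $U(t)H=H(\theta-t\Om,I)$. For a vector field $Y=Y(I)\cdot\nb_I$ put
\[
\{H_1,H_2\}_Y=\rd_\theta H_1\,YH_2-YH_1\,\rd_\theta H_2.
\]
The Poisson bracket is the case $Y=\Om\rd_E$, for which $\operatorname{div}Y=0$ with respect to $dx$. The flow $U(t)$ preserves all these brackets, and
\begin{equation}\label{ibp}
\int H_1\{H_2,H_3\}_Y\,dx=\int H_2\big(\{H_3,H_1\}_Y+(\operatorname{div}Y)H_1\rd_\theta H_3\big)dx .
\end{equation}
Define
\[
Z=\Om_\ell\rd_E-\Om_E\rd_\ell,\qquad \cN=|\nb_I\Om|^{-2}\nb_I\Om\cdot\nb_I,\qquad V=|\nb_{p,\ell}\Om|^{-2}\nb_{p,\ell}\Om\cdot\nb_{p,\ell}.
\]
The first two are written in the chart. The third is written in $(R,p,\ell)$ and exists by nondegeneracy. We have $Z\Om=0$ and $\cN\Om=V\Om=1$. Any vector field annihilating $\Om$ is a combination of $\rd_\theta$ and $Z$.

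\section{Linear Estimates}\label{sec:lin}

Fix a reference and write $\cH=L^2([1,T];H^1_R)$. The weights $a,b$ below are time independent and bounded in $C^4$, and the fields $Y$ are bounded in $C^1$. All objects may be vector or matrix valued. A subscript $k$ denotes the $k$-th Fourier coefficient in $\theta$.

\subsection{Velocity averaging}
\begin{lem}\label{lem:avg}
Let $d\ge1$ and let $\psi\in\cH$ be supported in $|t-t_0|\le4d$. Put
\[
\Xi=\int U(t_0-t)[b\psi]dt,\quad \Xi^\sharp=\int(t-t_0)U(t_0-t)[b\psi]dt,\quad \Xi^\flat=\int U(t_0-t)\nb_I[b\psi]dt,
\]
so that $\nb_I\Xi=\nb\Om\,\rd_\theta\Xi^\sharp+\Xi^\flat$. Then
\begin{equation}\label{avg}
\||\rd_\theta|^{3/2}\Xi\|_{L^2}+d^{-1/2}\big(\|\Xi\|_{L^2}+\|\jap{\rd_\theta}^{1/2}\Xi^\flat\|_{L^2}\big)+d^{-1}\|\jap{\rd_\theta}^{1/2}\nb\Xi\|_{L^2}\ls\|\psi\|_\cH .
\end{equation}
If instead $\psi$ equals a fixed $\psi_0(R)$ on an interval and vanishes elsewhere, then
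\begin{equation}\label{avgstatic}
\|\rd_\theta\Xi\|_{L^2}+d^{-1}\|\Xi\|_{H^1}\ls\|\psi_0\|_{H^1}.
\end{equation}
\end{lem}
\begin{proof}
\step1{Unit intervals} We claim that, for $b(t,x)$ bounded in $C^3_x$,
\begin{equation}\label{avgloc}
\Big\|\int_0^1U(-t)[b\psi]dt\Big\|_{H^{1/2}}\ls\|\psi\|_{L^2_{t,R}}.
\end{equation}
We may assume that $\psi$ lives on a short time interval. Extend it to $R\in\mathbb R$ and decompose it into pieces $\psi_\mu$ of dyadic frequency $\mu$ in $R$. Call the corresponding integrals $\Xi_\mu$.

Let $R_\sigma(x)$ be the radius after flowing for time $\sigma$. Then $\sigma^{-1}\rd_pR_\sigma=\bar h_{pp}+O(\sigma)$ is bounded in $C^2$, and bounded below for small $\sigma$. For $\mu>1$, write $\psi_\mu$ as a second derivative and integrate by parts twice in $p$. This gives
\[
|\jap{U(t'-t)[b\psi_\mu(t)],b\psi_\mu(t')}|\ls\jap{\mu(t-t')}^{-2}\|\psi_\mu(t)\|_{L^2}\|\psi_\mu(t')\|_{L^2},
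\]
which is trivial for $\mu=1$. By Schur's test, $\|\Xi_\mu\|_{L^2}\ls\mu^{-1/2}\|\psi_\mu\|_{L^2}$.

The gradient of $\Xi_\mu$ is a sum of integrals of the same type involving $\psi_\mu$ and $\rd_R\psi_\mu$. So $\|\nb\Xi_\mu\|_{L^2}\ls\mu^{1/2}\|\psi_\mu\|_{L^2}$. The part of $\Xi_\mu$ at frequency $\mu'$ therefore has $H^{1/2}$ norm at most $C\min(\mu/\mu',\mu'/\mu)^{1/2}\|\psi_\mu\|_{L^2}$. Summing gives \eqref{avgloc}.

\step2{Summation} Write $\Xi=\sum_{n\in\mathbb Z}U(-n)H^n$, where $H^n=\int_0^1U(-t)[b\psi(t_0+n+t)]dt$. Applying \eqref{avgloc} also to first derivatives gives $\sum_n\|H^n\|^2_{H^{3/2}}\ls\|\psi\|_\cH^2$. For $k\ne0$ we have
\[
\|\Xi_k\|_{L^2}^2=\Big\|\sum_ne^{ikn\Om}H^n_k\Big\|_{L^2}^2\ls\sum_n\big(\|H^n_k\|_{L^2}^2+k^{-2}\|\nb_IH^n_k\|_{L^2}^2\big).
\]
To see this, use $\Om$ as a local coordinate, take the Fourier transform in it with dual variable $\xi$, and apply Cauchy--Schwarz with the weights $\jap{\xi/k-n}$. Multiplying by $|k|^3$ and summing bounds the first term in \eqref{avg}.

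The second term is bounded by \eqref{avgloc} and Cauchy--Schwarz over $O(d)$ unit intervals. The third follows from the first two, applied also to $\Xi^\sharp$. For \eqref{avgstatic}, use $\Om\rd_\theta U(t_0-t)=\frac d{dt}U(t_0-t)$ and integrate by parts in $t$ in $\rd_\theta\Xi$ and $\rd_\theta\Xi^\sharp$.
\end{proof}

\subsection{The echo operator}
Given a profile $F(x)$, define
\[
g_v(t)=-\int_1^tU(t-\tau)\{U(\tau)F,av(\tau)\}_Y\,d\tau,\qquad \cK_Fv=\cG\int b\,g_v\,dp\,d\ell .
\]

\begin{lem}\label{lem:echo}
The following estimates hold.
\begin{enumerate}
\item For $\omega>0$, $\|e^{-\omega\sqrt t}\cK_Fv\|_\cH\ls\|F\|_{C^2}(T^{1/2}+\omega^{-2})\|e^{-\omega\sqrt t}v\|_\cH$.
\item If $v$ is time independent, then $\|\cK_Fv\|_\cH\ls T\|F\|_{L^\infty}\|v\|_{H^1}$.
\item If $F=F(I)$, then $\|\cK_F\|_{\cH\to\cH}\ls T^{1/2}\|F\|_{C^1}$.
\item Up to an error $O(T^{1/2}\|F\|_{L^\infty}\|v\|_\cH\|\psi\|_\cH)$, the form $Q=\iint b\psi\,g_v\,dx\,dt$ equals
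\[
-\iint_{\tau<t}(t-\tau)\int F\,(Y\Om)\;\rd_\theta U(-\tau)[av(\tau)]\;\rd_\theta U(-t)[b\psi(t)]\,dx\,d\tau\,dt .
\]
\end{enumerate}
\end{lem}
\begin{proof}
\step1{Decomposition} Since $\cG:H^{-1}\to H^1$, it suffices to estimate $Q$. Split $\{\tau<t\}$ into two parts. The first is the strip where $\tau$ and $t$ lie in equal or adjacent unit dyadic intervals. By \eqref{ibp} it contributes $O(\|F\|_{L^\infty}\|v\|_\cH\|\psi\|_\cH)$, and so does the same part of the integral in (4).

The rest is a disjoint union of squares $J\times J'$. Here $J<J'$ are dyadic intervals of equal length $d\ge1$ that are not adjacent but have adjacent parents. Put $t_0=\max(1,\inf J)$. Let $\Phi$ and $\Xi$ be the integrals of Lemma~\ref{lem:avg} for $av1_J$ and $b\psi1_{J'}$. The square contributes
\[
Q_{J,J'}=-\int\Xi\,\{U(t_0)F,\Phi\}_Y\,dx .
\]

\step2{One square} Normalize $\|v1_J\|_\cH=\|\psi1_{J'}\|_\cH=1$. If $F=F(I)$, then $Q_{J,J'}=\int\Xi\,YF\,\rd_\theta\Phi\,dx=O(d^{1/2}\|F\|_{C^1})$. In general, \eqref{ibp} and \eqref{avg} give
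\begin{equation}\label{square}
Q_{J,J'}=-\int U(t_0)F\,(Y\Om)\big(\rd_\theta\Phi\,\rd_\theta\Xi^\sharp-\rd_\theta\Phi^\sharp\,\rd_\theta\Xi\big)dx+O(d^{1/2}\|F\|_{L^\infty}).
\end{equation}
Summing over the squares of each size by Cauchy--Schwarz, and then over $d\le T$, proves (3) and (4).

The integral in \eqref{square} is $O(d\|F\|_{L^\infty})$. If $F$ has zero mean in $\theta$, there is a second bound. Expand in Fourier series, write $e^{-int_0\Om}=i(nt_0)^{-1}\cN e^{-int_0\Om}$, and integrate by parts in $I$. The term with $\Xi^\sharp$ is at most
\[
\frac C{t_0}\sum_{\substack{k+l+n=0\\ n\ne0}}\frac{\|F_n\|_{C^1}}{|n|}\,|k||l|\big(\|\Phi_l\|_{H^1}\|\Xi^\sharp_k\|_{L^2}+\|\Phi_l\|_{L^2}\|\Xi_k^\sharp\|_{H^1}\big).
\]
For $kl\ne0$ the ratio $|k/l|$ and its inverse are $O(|n|)$. So \eqref{avg} bounds this by
\[
Cd^2t_0^{-1}\sum_{n\ne0}|n|^{-1/2}\|F_n\|_{C^1}\ls d^2t_0^{-1}\|F\|_{C^2}.
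\]
The term with $\Phi^\sharp$ is the same. Splitting $F$ into its mean and the remainder, we conclude that
\[
|Q_{J,J'}|\ls\|F\|_{C^2}(d^{1/2}+y^2),\qquad y=d\,(t_0+4d)^{-1/2}.
\]

\step3{Summation} Since $\sqrt{\inf J'}-\sqrt{\sup J}\ge y/2$, the weights in (1) contribute a factor $e^{-\omega y/2}$. A given $t$ lies in $O(1)$ squares of each size, and for these $y\sim d/\sqrt t$. The same holds for a given $\tau$, with $y\sim d/\sqrt{\tau+d}$. In both cases $y$ grows geometrically with $d$, so
\[
\sum_d\big(d^{1/2}+y^2e^{-\omega y/2}\big)\ls T^{1/2}+\omega^{-2}.
\]
Cauchy--Schwarz now gives (1).

For (2), \eqref{ibp} and \eqref{avgstatic} give $|Q_{J,J'}|\ls d\|F\|_{L^\infty}\|v\|_{H^1}\|\psi1_{J'}\|_\cH$. There are $O(T/d)$ squares of size $d$, and $\sum_dd(T/d)^{1/2}\ls T$.
\end{proof}

\subsection{The linearized system}
\begin{prop}\label{prop:lin}
Let $T\le T_f+1$. Suppose that on $[1,T]$
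\[
\cL g+\{g,\varphi\}+\sum_i\{U(t)F_i,a_iv\}_{Y_i}=\cF,\qquad v=\cG\int b\,g\,dp\,d\ell+r_0+r .
\]
Here the sum is finite, $\|F_i\|_{C^2}\ls\e$, $|\nb\varphi|\ls\e_1t^{-6}$, and $r_0$ is time independent. If $c$ and $\e$ are small, then
\[
\sup_t\big(\|g\|_{L^2}+\|v\|_{H^2}\big)\ls T^\delta\Big(\|g(1)\|_{L^2}+\|r_0\|_{H^2}+T^{1/2}\big(\|\cF\|_{L^1L^2}+\|r\|_{L^\infty H^2}\big)\Big).
\]
\end{prop}
\begin{proof}
Let $g_v$ and $\cK$ be the sums over $i$ of the objects above. Then $g_v=-U(t)\sum\{F_i,\Phi_i\}_{Y_i}$, where $\Phi_i=\int_1^tU(-\tau)[a_iv]d\tau$. Direct differentiation gives $\|\nb g_v\|_{L^2}\ls\e t^4\|v\|_{L^\infty H^2}$. The remainder $\tilde g=g-g_v$ solves
\[
\cL\tilde g+\{\tilde g,\varphi\}=\tilde\cF:=\cF-\{g_v,\varphi\}.
\]
Let $\cD$ be the bracket on the right of the asserted estimate, plus $T^{1/2}\e\e_1\|v\|_{L^\infty H^2}$. Then $T^{1/2}\|\tilde\cF\|_{L^1L^2}\ls\cD$. Since Hamiltonian flows preserve $dx$, also $\|\tilde g\|_{L^\infty L^2}\ls\cD$.

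Let $g_0$ be the $\theta$-average of $g(1)$, and put $\Xi_\tau=\int_\tau^TU(\tau-t)[b\psi]dt$. By Duhamel's formula and \eqref{ibp},
\[
\iint b\psi(\tilde g-g_0)\,dx\,dt=\jap{g(1)-g_0,\Xi_1}+\int_1^T\big(\jap{\tilde\cF,\Xi_\tau}-\jap{\tilde g,\{\varphi,\Xi_\tau\}}\big)d\tau .
\]
By \eqref{avg} this is $O((1+\e_1T)\cD\|\psi\|_\cH)$.

Write $v=v_0+v_1$, where $v_0=\cG\int bg_0\,dp\,d\ell+r_0$ is time independent. The last bound and Lemma~\ref{lem:echo}(2) give $\|(1-\cK)v_1\|_\cH\ls(1+\e_1T)\cD$. Take $\omega=C\sqrt\e$ in Lemma~\ref{lem:echo}(1). Then $\cK$ has weighted norm at most $\frac12$, and so
\[
\|v_1\|_\cH\ls e^{C\sqrt{\e T}}(1+\e_1T)\cD .
\]
By Lemma~\ref{lem:avg}, $\|g_v\|_{L^2}\ls\e\sum\|\nb\Phi_i\|_{L^2}\ls\e T(\|v_0\|_{H^1}+\|v_1\|_\cH)$. Also $\|v\|_{H^2}\ls\|g\|_{L^2}+\cD$. The left side of the estimate is therefore at most $Ce^{C\sqrt{\e T}}(1+\e_1T)^2\cD$.

The factor in front of $\cD$ is bounded if $T\le\e^{-1/2}$. Otherwise it is at most $C\e^{-C\sqrt c}(\log1/\e)^6\ls T^\delta$, for small $c$. Finally we absorb the term $T^{1/2+\delta}\e\e_1\|v\|_{L^\infty H^2}$.
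\end{proof}

\section{Bootstrap Assumptions and Main \emph{a priori} Estimates}\label{sec:BA}

Let $P_\lambda$ be mollification at scale $1/\lambda$. We use a smooth kernel of integral one and small compact support, whose moments of orders $1$ to $N+2$ vanish. For functions of $R$ we take the kernel one-sided, so that $P_\lambda$ only uses values at larger radii.

For $\lambda\ge1$, let $(f^\lambda,u^\lambda)$ be the solution with data $P_\lambda f_\init$ and $\Psi^\lambda=\Psi_0+P_\lambda(\Psi-\Psi_0)$. It satisfies \eqref{local}, and
\begin{equation}\label{dlambda}
\|\lambda\rd_\lambda f^\lambda(1)\|_{L^\infty}+\|\lambda\rd_\lambda\Psi^\lambda\|_{C^1}\ls\e\lambda^{-N-1}.
\end{equation}
Let $D^j$ denote any product of $j$ fields from $\{\rd_t,t\rd_t,\rd_R\}$. Our bootstrap assumptions on $[1,T]$ are that $f$ is supported in $\mathcal S(\fK_1)$ and that
\begin{equation}\label{BA}
\|D^j(u(t)-u(T'))\|_{C^{2,1/5}}\le\e_1t^{j-N-\frac15},\qquad j\le N,\quad1\le t\le T'\le T .
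\end{equation}
Here $D^j$ acts on $(t,R)$, and the H\"older norm is in $R$.

\begin{thm}\label{thm:BT}
Let $2\le T\le T_f+1$ and $\mu\ge1$. Suppose that the solutions with $1\le\lambda\le\mu$ exist on $[1,T]$ and satisfy the bootstrap assumptions. Then \eqref{BA} holds for all of them with $C\e$ in place of $\e_1$, where $C$ is independent of $\e,T,\mu$. Moreover, their supports stay in a smaller neighborhood of $\mathcal S(\fK)$.
\end{thm}

We assume these hypotheses throughout Sections~\ref{sec:f} and~\ref{sec:metric}, and often drop the superscript $\lambda$. Only derivatives up to a fixed order $M=M(N)$ will be used. The constants $c$ and $\e_0$ are chosen after $M$.

Call a reference \emph{adapted} if $\|\bar u-u_0\|_{C^{N+2}}\ls\e_1$ and $z=u-\bar u$ satisfies
\begin{equation}\label{adapted}
\|D^jz\|_{C^2}\ls\e_1t^{j-N-\frac18},\qquad j\le N .
\end{equation}
By \eqref{BA} with $t=1$ and by \eqref{local}, $\|u(T)-u_0\|_{C^{N+2,1/5}}\ls\e_1$. Hence $u(T)$ is adapted. So is
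\begin{equation}\label{mollref}
\bar u=u_0+P_\Lambda(u(T)-u_0),\qquad\Lambda\ge T^{1-\delta}.
\end{equation}
Indeed, $\|u(T)-\bar u\|_{C^{j+2}}\ls\e_1\Lambda^{j-N-1/5}\le\e_1T^{j-N-1/8}$ for $j\le N$.

Along characteristics $\ell$ is constant and $\frac d{dt}\bar h=\{\bar h,\varphi\}=O(\e_1t^{-6})$. This proves the statement about supports.

\section{Estimates on the Distribution Function and Its Derivatives}\label{sec:f}

\subsection{Setting up commutator estimates}
Fix an adapted reference. Put $S=t\rd_t-\Om\cN$, and let $\Gamma^j$ denote any product of $j$ fields from $\{\rd_t,S,\rd_\theta,Z\}$. We have $[\cL,S]=\cL$, and the other three fields commute with $\cL$. Also
\[
|\nb H|\ls t\sum|\Gamma H|,\qquad \Gamma\{H_1,H_2\}_Y=\{\Gamma H_1,H_2\}_Y+\{H_1,\Gamma H_2\}_Y+\{H_1,H_2\}_{[\Gamma,Y]} .
\]
Hence \eqref{V2} gives
\begin{equation}\label{commuted}
\cL\Gamma^jf+\{\Gamma^jf,\varphi\}=\sum_{\substack{j_1+j_2+j_3\le j\\ j_1\le j-1}}\{\Gamma^{j_1}f,\Gamma^{j_2}\varphi\}_{Y_{j_3}},
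\end{equation}
where $Y_{j_3}$ is a constant multiple of a $j_3$-fold commutator with $\Om\rd_E$.

On functions of $(t,R)$, each $\Gamma$ acts as a combination of the fields $D$. In the other direction, $\rd_R-(\rd_R\Om)V$ and $t\rd_t-\Om V=S+\Om(\cN-V)$ are combinations of the fields $\Gamma$. The first involves only $\rd_\theta$ and $Z$. Integrating $V$ by parts in $(p,\ell)$ gives
\begin{equation}\label{lift}
D\int H\,dp\,d\ell=\int\Big(\sum c_0\Gamma+c_1\Big)H\,dp\,d\ell .
\end{equation}
The coefficients $c_i$ involve at most $i+1$ derivatives of $X^{\pm1}$ and $\Om$. The same is true of $Y_i$.

\subsection{Low order estimates}
\begin{prop}\label{prop:low}
For an adapted reference and $t\in[1,T]$:
\begin{enumerate}
\item $|\Gamma^jf|\ls\e$ for $j\le5$.
\item $|\rd_\theta^{i_1}\rd_E^{i_2}Z^{i_3}f|\ls\e t^{i_2}$ for $i_1+i_2+i_3\le N$, and $\|u-u_0\|_{C^{N+2}}\ls\e$.
\item The profile $F=U(-T)f(T)$ satisfies $\|F\|_{C^3}\ls\e$, and $|\nb\Gamma^j(f-U(t)F)|\ls\e\e_1$ for $j\le1$.
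\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{adapted} and \eqref{tame},
\begin{equation}\label{phidecay}
|\nb\Gamma^j\varphi|\ls\e_1t^{j-6-\frac18}\quad(j\le5),\qquad \|\varphi\|_{C^i}\ls\e_1t^{(i-2)_+-N-\frac18}\quad(i\le N+1).
\end{equation}
For $j\le5$, the right side of \eqref{commuted} is thus at most $C\e_1t^{-1/8}\sum_{i\le5}|\Gamma^if|$. Since $\e_1T^{7/8}\ll1$, Gr\"onwall's inequality along characteristics gives (1).

For (2), commute up to $N$ times with $\rd_\theta$, $Z$ and $\tilde\Gamma=\rd_\theta+t^{-1}\cN$. We have $[\cL,\tilde\Gamma]=-t^{-1}\tilde\Gamma$, which has the damping sign. A gradient again costs $t$ times one of these fields. The Gr\"onwall factor is $t\|\varphi\|_{C^{N+1}}\ls\e_1t^{-1/8}$, as before. This bounds $f$ under products of $\rd_\theta$, $Z$ and $t^{-1}\cN$, which is the first claim. The second follows by induction from \eqref{E} and from \eqref{lift} with $D=\rd_R$.

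For (3), $\tilde f=U(-t)f$ solves $\rd_t\tilde f+\{\tilde f,U(-t)\varphi\}=0$. Since $\|U(-t)\varphi\|_{C^4}\ls\e_1t^{-1/8}$, we get $\|\tilde f\|_{C^3}\ls\e$. The equation and \eqref{phidecay} then give
\[
\|\tilde f(t)-F\|_{C^2}+t\|\rd_t\tilde f\|_{C^1}\ls\e\e_1t^{-1}.
\]
Now $S$, $\rd_\theta$ and $Z$ commute with $U(t)$, while $\rd_tU(t)=U(t)(\rd_t-\Om\rd_\theta)$. The gradient costs one factor of $t$, and (3) follows.
\end{proof}

The same commutation relations show that $\Gamma U(t)F=U(t)F'$ for a profile $F'$ with $\|F'\|_{C^2}\ls\e$.

\subsection{High order estimates}
\begin{prop}\label{prop:high}
Let $\Lambda\ge\max(\lambda,T^{1-\delta})$ and $j\le M$. Let $b(x)$ have bounded derivatives in $(p,\ell)$. Then on $[1,T]$,
\[
\|D^j(u^\lambda-u_0)\|_{H^2}+\Big\|(t\rd_t)^j\int bf^\lambda\,dp\,d\ell\Big\|_{L^2}\ls\e\Lambda^j .
\]
\end{prop}
\begin{proof}
Use the reference \eqref{mollref}. By Proposition~\ref{prop:low}(2), $\|\bar u-u_0\|_{C^k}\ls\e\Lambda^{(k-8)_+}$. Say that a function $c(x,z)$, for small $z$, has \emph{order $i$} if $\|c\|_{C^k}\ls_k\Lambda^{(i+k-6)_+}$ for all $k$. Orders add under products and rise by one under differentiation. By \eqref{tame}, $c_i$ and $Y_i$ above have order $i$. Put
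\[
\cM_j=\sup_{t\le T}\sum_{i\le j}\big(\|\Gamma^if\|_{L^2}+\|D^iz\|_{H^2}\big).
\]
We prove by induction that
\begin{equation}\label{claim}
\cM_j\ls\e\Lambda^{(j-3)_+}.
\end{equation}
This implies the proposition. For the velocity integral, replace $t\rd_t$ by $t\rd_t-\Om V$ as in \eqref{lift}; this differentiates $b$ only in $(p,\ell)$. The case $j=0$ of \eqref{claim} is known. Assume it below order $j$, and recall that $H^2\subset C^1$.

\step1{The field equation} Subtract the background equation from \eqref{E}, apply $D^j$, and use \eqref{lift}. We claim that
\begin{equation}\label{fieldj}
D^jz=\cG\int\sum b\,\Gamma^jf\,dp\,d\ell+r,\qquad \|r\|_{H^2}\ls\e\Lambda^{(j-4)_+}+\e\cM_j,
\end{equation}
with time-independent weights $b$ of order $0$.

Indeed, the terms containing $D^jz$, $D^jz'$ or $\Gamma^jf$ are linear in them. Evaluating their coefficients on the background costs $\e\cM_j$. Every other term is a product of total order at most $j$ with at least one small factor. Its factors are of three kinds:
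\begin{itemize}
\item $D^iz$, $D^iz'$ or $\Gamma^if$ with $i\le j-1$, of size $\e\Lambda^{(i-3)_+}$;
\item coefficients of order $i$;
\item derivatives of order at most $i+2$ of $\bar u-u_0$, or at most $i+1$ of $\Psi^\lambda-\Psi_0$, of size $\e\Lambda^{(i-6)_+}$.
\end{itemize}
The exponents of $\Lambda$ add up to at most $(j-4)_+$. This proves \eqref{fieldj}. With Proposition~\ref{prop:low}(1), it gives \eqref{claim} for $j\le5$.

\step2{The Vlasov equation} Let $j\ge6$. Since $\varphi=c(x,z)\cdot z$ with $c$ of order $0$, the function $\Gamma^{j_2}\varphi$ is a sum of terms
\begin{equation}\label{phiexp}
c_i(x,z)\,D^{i_1}z\cdots D^{i_k}z,\qquad k\ge1,\quad i+i_1+\dots+i_k\le j_2,
\end{equation}
with $c_i$ of order $i$. A term on the right of \eqref{commuted} has $L^2$ norm at most
\[
C\Lambda^{(j_3-6)_+}\,t\,\cM_{j_1+1}\|\nb\Gamma^{j_2}\varphi\|_{L^\infty}.
\]
We distinguish three cases.

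(i) $j_2\le4$. By \eqref{phidecay}, $\int t\|\nb\Gamma^{j_2}\varphi\|_{L^\infty}dt\ls\e_1$. The term is $O(\e_1\cM_j+\e_1\e\Lambda^{j-3})$ in $L^1L^2$.

(ii) $5\le j_2\le j-2$. By \eqref{phiexp}, $|\nb\Gamma^{j_2}\varphi|\ls\e\Lambda^{j_2-3}$. Also $(j_3-6)_++(j_1-2)_+\le j-j_2-2$. The term is $O(\e^2T^2\Lambda^{j-5})$ in $L^1L^2$.

(iii) $j_2\ge j-1$. Now $j_1+j_3\le1$, so $|\nb\Gamma^{j_1}f|\ls\e t$. The terms \eqref{phiexp} with all $i_q\le j-2$ are $O(\e\Lambda^{j-5})$ in $C^1$. They contribute as in (ii). In the others $i\le1$, and all but one of the $i_q$ are at most $1$. By \eqref{adapted}, their sum is
\[
\sum a\,D^jz+\sum a\,D^{j-1}z+O_{H^1}(\e_1t^{-5}\cM_j),
\]
with time-independent weights $a$ of order $1$. The error contributes $\e\e_1\cM_j$ in $L^1L^2$. Finally replace $\Gamma^{j_1}f$ by $\Gamma^{j_1}U(t)F$. By Proposition~\ref{prop:low}(3) this costs $\e\e_1T\cM_j$.

\step3{Conclusion} Thus $g=(\Gamma^jf)$ and $v=(D^jz,D^{j-1}z)$ solve a system as in Proposition~\ref{prop:lin}. We take $r_0=0$ and put all of $D^{j-1}z$ into $r$. Weights of order $1$ are bounded in $C^4$, as required. We have
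\begin{gather*}
\|g(1)\|_{L^2}\ls\e\Lambda^{j-6},\qquad \|r\|_{L^\infty H^2}\ls\e\Lambda^{j-4}+\e\cM_j,\\
\|\cF\|_{L^1L^2}\ls(\e_1+\e\e_1T)\cM_j+\e\Lambda^{j-3}(\e_1+\e T^2\Lambda^{-2}),
\end{gather*}
the first by \eqref{local}. Now $T^{1/2+\delta}\le\Lambda$, and $T^{1/2+\delta}(\e_1+\e\e_1T+\e T^{2\delta})\le\e^{1/4}$. So Proposition~\ref{prop:lin} gives $\cM_j\ls\e\Lambda^{j-3}+\e^{1/4}\cM_j$, which proves \eqref{claim}.
\end{proof}

\section{Estimates on the Metric Components}\label{sec:metric}

\subsection{Low frequency data}
\begin{lem}\label{lem:static}
If $\lambda\le T^{1-\delta}$, then $\|\rd_tu^\lambda\|_{H^1}\ls\e T^{-10N}$ on $[T/2,T]$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:high} we may assume that $T$ is large. Put $L=T^{\delta/2}$ and fix $t_0\in[T/3,T]$. Use $u(t_0)$ as the reference, and let $b=W(x,u(t_0))$. For $\|\psi\|_{H^1}\le1$ put $q(t)=\int(b\cdot\psi)f(t)\,dx$. Differentiating \eqref{E} in time gives
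\[
\|\rd_tu(t_0)\|_{H^1}\ls\sup_\psi|q'(t_0)| .
\]
Choose $\zeta\in C_c^\infty(-1,0)$ with integral one and vanishing moments of orders $1,\dots,k$, where $k=20N/\delta$. By Proposition~\ref{prop:high} with $\Lambda=T^{1-\delta}$, we have $|q^{(k+1)}|\ls\e T^{-k\delta}$ on $[T/4,T]$. Taylor's formula gives
\[
q'(t_0)=\int\zeta(\sigma)q'(t_0+L\sigma)d\sigma+O(\e T^{-10N}).
\]
Write $q=q_0+q_1$, where $q_0(t)=\int(b\cdot\psi)\,U(t-t_0)f(t_0)\,dx$. This is the Fourier transform of a measure of total variation $O(\e)$, carried by the frequencies $n\Om$, $n\in\mathbb Z$. The frequency $0$ does not contribute to $q_0'$, and the others are bounded away from $0$. Since $\hat\zeta$ decays rapidly, $q_0'$ contributes $O(\e L^{-k})=O(\e T^{-10N})$ to the integral.

By Duhamel's formula and \eqref{ibp},
\[
q_1(t)=\int_{t_0}^t\!\int f(\tau)\{U(\tau-t)[b\cdot\psi],\varphi(\tau)\}\,dx\,d\tau .
\]
Here $\|\nb\varphi(\tau)\|_{L^2}\ls\|u(\tau)-u(t_0)\|_{H^1}$. So on $[t_0-L,t_0]$ we have $|q_1|\ls\e L^3\sup_{[t_0-L,t_0]}\|\rd_tu\|_{H^1}$. Move the derivative from $q_1$ to $\zeta$. Since $C\e L^3\le T^{-1/2}$, we obtain
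\[
\|\rd_tu(t_0)\|_{H^1}\le C\e T^{-10N}+T^{-1/2}\sup_{[t_0-L,t_0]}\|\rd_tu\|_{H^1}.
\]
Iterate this $20N$ times, and then use $\|\rd_tu\|_{H^1}\ls\e$, which follows from Proposition~\ref{prop:high}.
\end{proof}

\subsection{Dependence on the frequency}
\begin{lem}\label{lem:lip}
On $[1,T]$ we have $\|\lambda\rd_\lambda f^\lambda\|_{L^2}+\|\lambda\rd_\lambda u^\lambda\|_{H^2}\ls\e T^\delta\lambda^{-N-1}$.
\end{lem}
\begin{proof}
Fix $\lambda$ and the reference $\bar u=u^\lambda(T)$. The pair $(g,v)=\lambda\rd_\lambda(f^\lambda,u^\lambda)$ satisfies
\[
\cL g+\{g,\varphi\}+\{f,\rd_uh(x,u)v\}=0
\]
and the linearization of \eqref{E}. Replace $f$ by $U(t)F$ and $\rd_uh(x,u)$ by $a=\rd_uh(x,\bar u)$. By Proposition~\ref{prop:low}(3) and \eqref{adapted}, this produces a source with $\|\cF\|_{L^1L^2}\ls\e\e_1T\|v\|_{L^\infty H^2}$.

In the field equation, evaluate all coefficients on the background. The variation of $\Psi^\lambda$ gives a time-independent $r_0$. By \eqref{dlambda}, $g(1)$ and $r_0$ are $O(\e\lambda^{-N-1})$, and
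\[
\|r\|_{H^2}\ls\e\big(\|g\|_{L^2}+\|v\|_{H^2}+\e\lambda^{-N-1}\big).
\]
Apply Proposition~\ref{prop:lin} and absorb the small terms.
\end{proof}

\subsection{Improving the bootstrap assumptions}
\begin{proof}[Proof of Theorem~\ref{thm:BT}]
We first show that each solution of the family satisfies
\begin{equation}\label{dyadic}
\|D^j(u(t)-u(T))\|_{C^{2,1/5}}\ls\e T^{j-N-\frac15},\qquad j\le N,\quad T/2\le t\le T .
\end{equation}
We use the usual interpolation inequalities in the variables $(t/T,R)$, and the inequality $\|\cdot\|_{C^{0,1/5}}\ls\|\cdot\|_{L^2}^{3/10}\|\cdot\|_{H^1}^{7/10}$ in $R$.

Let $\lambda\le T^{1-\delta}$. By Lemma~\ref{lem:static}, $u^\lambda(t)-u^\lambda(T)$ is $O(\e T^{1-10N})$ in $H^1$. By Proposition~\ref{prop:high}, its derivatives $D^i$ are $O(\e T^i)$ in $H^2$ for $i\le M$. For large $M$, interpolation gives \eqref{dyadic}.

Now let $T^{1-\delta}\le\lambda\le\lambda'\le2\lambda$. By Lemma~\ref{lem:lip}, $u^{\lambda'}-u^\lambda$ is $O(\e T^\delta\lambda^{-N-1})$ in $H^2$. By Proposition~\ref{prop:high}, its derivatives $D^i$ are $O(\e\lambda^i)$ in $H^2$. For large $M$, interpolation gives
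\[
\|D^j(u^{\lambda'}-u^\lambda)\|_{C^{2,1/5}}\ls\e T^\delta\lambda^{j-N-\frac3{10}+\delta}.
\]
The sum over dyadic $\lambda\ge T^{1-\delta}$ is at most $C\e T^{j-N-\frac3{10}+(N+3)\delta}$. Since $(N+3)\delta\le\frac1{10}$, this proves \eqref{dyadic} for all members of the family.

The same argument applies with any $T'\in[2,T]$ in place of $T$. Sum over dyadic time intervals and use \eqref{local} on $[1,2]$. This gives \eqref{BA} with constant $C\e$.
\end{proof}

\section{Continuity Argument: Proof of the Main Theorem}\label{sec:cont}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\mu$. By \eqref{local}, the bootstrap assumptions hold on $[1,2]$ for all $\lambda\le\mu$. The solutions are smooth in $(\lambda,t,x)$, and $\lambda$ ranges over a compact set. For small $\e$ we have $C\e\le\e_1/2$. So Theorem~\ref{thm:BT} and the continuation criterion show that the assumptions hold up to $T=T_f+1$, with constant $C\e$.

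Let $\mu\to\infty$. By Lemma~\ref{lem:lip}, $(f^\mu,u^\mu)$ converges in $L^2\times H^2$. By Proposition~\ref{prop:low}(2) it is bounded in $C^N\times C^{N+2}$. The limit is thus the classical solution with the given data. It is of class $C^{N+1}$ by propagation of regularity, and it satisfies \eqref{BA} with constant $C\e$.

Taking $D^j=\rd_R^{j-1}t\rd_t$ gives (4), and hence (3). The proof of Proposition~\ref{prop:low}(2) uses only $N+1$ derivatives of $f$. Applied to the limit with reference $u(T)$, it gives (2) and (5). Finally (1) follows from (2) and \eqref{tame}.
\end{proof}

\section{Echoes: Proof of Theorem~\ref{thm:echo}}\label{sec:echo}

Here $\Psi=\Psi_0$, $u=(\alpha,A,\beta)$, and constants may depend on $n$. Put $\mathsf L=\log(1/\e)$.

\subsection{A static solution}
The analytic function $\rd_E\Om_0$ is not identically zero, since the period tends to infinity as $E\to1$ for $\ell>16m^2$. Choose $I_*=(E_*,\ell_*)$ in the interior of $\fK$ with $\rd_E\Om_0(I_*)\ne0$. Let $F_0\ge0$ be a Gevrey-$2$ function, supported close to $I_*$ and equal to $1$ near $I_*$. Set
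\[
f^s=\e\mathsf L^{-1}F_0(h(x,\bar u),\ell)
\]
outside the potential barrier, and $f^s=0$ inside it. Then \eqref{E} becomes an ODE for $\bar u$. Its solution is $O(\e/\mathsf L)$-close to $u_0$ in every $C^k$. By uniqueness and parity in $p$, $\bar\beta=0$ for $r\ge3m$. The pair $(f^s,\bar u)$ is a static solution, and we take $\bar u$ as the reference.

Gevrey classes are preserved by composition, by the implicit function theorem \cite{Kom79}, and by solving ODEs with parameters \cite{Kom80}. So $\bar u$, $X^{\pm1}$ and $\Om$ are Gevrey-$2$ near the orbit $I_*$, uniformly in $\e$. Put $\Om_*=\Om(I_*)$, $a=\rd_uh(x,\bar u)$ and $b=W(x,\bar u)$. Define functionals on $H^1_R$ by
\[
\cA_l(I)v=\frac1{2\pi}\int(a\cdot v)e^{-il\theta}d\theta,\qquad \cB_k(I)\psi=\frac1{2\pi}\int(b\cdot\psi)e^{ik\theta}d\theta .
\]
Since $R$ is monotone on each half of an orbit, $v\circ R$ has bounded variation in $\theta$. So their norms are $O(1/|l|)$ and $O(1/|k|)$. Since $H^1\subset C^{0,1/2}$, they are uniformly $\frac12$-H\"older in $I$. Write $\cA_l=\cA_l(I_*)$ and $e_k=\cG\cB_k(I_*)\in H^1$.

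\begin{lem}\label{lem:coupling}
For $l\ge1$ we have $\fg_l:=\cA_le_l=-c_*l^{-2}+O(l^{-3})$, where $c_*\sim1$ is positive.
\end{lem}
\begin{proof}
By \eqref{green}, $\fg_l=(2\pi)^{-2}\int_0^{2\pi}e^{-il\vartheta}\mathcal J(\vartheta)d\vartheta$, with
\[
\mathcal J(\vartheta)=\int_0^{2\pi}\big(R(\theta-\tfrac\vartheta2)-R(\theta+\tfrac\vartheta2)\big)_+\,\mathsf k(\theta+\tfrac\vartheta2,\theta-\tfrac\vartheta2)\,d\theta .
\]
Here $\mathsf k$ is smooth and $\mathsf k(\theta,\theta)=a\cdot b$. The function $R(\theta)$ is even with nondegenerate extrema. It is therefore a smooth function of $\cos\theta$ with negative derivative. So the difference inside the bracket is $-\sin\theta\sin\frac\vartheta2$ times a smooth positive function.

It follows that $\mathcal J$ is smooth on $[0,2\pi]$ and vanishes at the endpoints. Moreover
\[
\mathcal J'(0)-\mathcal J'(2\pi)=\int|\rd_\theta R|\,a\cdot b\,d\theta=:(2\pi)^2c_*,
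\]
which is positive by \eqref{positive}. Integrate by parts three times.
\end{proof}

\subsection{The initial data}
Set
\begin{gather*}
q=\lceil\mathsf L^2\rceil,\quad l_0=q^3,\quad l_1=l_0^6,\quad\nu=l_1^{-6},\quad t_1=\nu^{-7},\quad\e_2=\e t_1^{-n-1},\quad\kappa=\e_2\nu,\\
T_0=\frac{e^2l_0^2}{c_*\kappa},\quad T=\Big(1+\frac{2q}{l_0}\Big)T_0,\quad T_1=T_0+T^{2/3},\quad\nu'=T^{-1/2},\quad\eta=e^{-q}.
\end{gather*}
Then $\e^{-1}+t_1\le T_0\le T\le\e^{-1}\mathsf L^{\mathfrak b}$ for some $\mathfrak b(n)$. We now use the time $t=s+t_1$. A quantity is \emph{negligible} if it is $O(e^{-c'/\nu})$ for some $c'>0$. Such quantities may be multiplied by any fixed power of $T$ or of $e^q$.

Let $\chi$ be a multiple of the autocorrelation of a nonnegative Gevrey-$2$ bump, supported in $[-1,1]$, with $\chi(0)=1$. Then $\check\chi(y)=\frac1{2\pi}\int\chi(\xi)e^{-iy\xi}d\xi$ is nonnegative, has integral one, and is $O(e^{-c'|y|^{1/2}})$. Put $\check\chi_\nu(y)=\nu\check\chi(\nu y)$. Using $(\Om,\ell)$ as coordinates near $I_*$, define
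\[
F_1=C_1\,\chi\Big(\frac{\Om-\Om_*}\nu\Big)\chi\Big(\frac{\ell-\ell_*}\nu\Big),\qquad
F_2=C_2\,\frac{\Om|\Om_E|}{\nu'^2}\,\chi\Big(\frac{\Om-\Om_*}{\nu'}\Big)\chi\Big(\frac{\ell-\ell_*}{\nu'}\Big).
\]
The real constants $C_1,C_2$ are fixed by
\begin{equation}\label{norml}
-\pi\!\int F_1\Om_Ee^{-iy(\Om-\Om_*)}dI=\nu\check\chi_\nu(y),\qquad 2\pi\!\int F_2\Om^{-1}e^{-iy(\Om-\Om_*)}dI=\check\chi(\nu'y).
\end{equation}
The wave and the seed are
\[
f^w=\e_2F_1\cos(\theta-t\Om),\qquad f^p=2\eta F_2\operatorname{Re}e^{il_0(\theta-t\Om)+il_0T_1(\Om-\Om_*)}.
\]
The sum $f^a=f^s+f^w+f^p$ solves $\cL f^a=0$. We take $f_\init=f^a(t_1)$. For small $\e$ it is nonnegative, it is supported in $\mathcal S(\fK)$, and $\|f_\init\|_{C^n}\le\e$.

Let $\sigma=\cG\int b(f^w+f^p)\,dp\,d\ell$. By nondegeneracy, $\Om$ can be used locally as one of the variables of integration. The amplitudes are Gevrey-$2$ at scales $\nu$ and $\nu'$. By non-stationary phase, the part of $\sigma$ due to $f^w$ is $O(e^{-c'\nu^{-3}})$ for $t\ge t_1$. The part due to $f^p$ obeys the same bound for $|t-T_1|\ge T^{2/3}$.

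\subsection{Reduction to a Volterra equation}
Let $v=u-\bar u$. Let $T'\le T$ be maximal such that the solution exists on $[t_1,T']$ with $\|v\|_{C^1}\le T^{-3}$. On this interval the energy of a particle changes by $O(T^{-2})$. So the support stays in the chart, and the solution can be continued.

Call a bound in $L^2_tH^1$ \emph{causal} if it holds on every initial subinterval. A causal bound remains true with any nonincreasing weight in time.

\begin{lem}\label{lem:volterra}
Let $\cK=\cK_{\e_2F_1\cos\theta}$, with $Y=\Om\rd_E$ and $v$ extended by zero to $t<t_1$. Then $v=\sigma+\cK v+\cR_0$ on $[t_1,T']$, with the causal bound $\|\cR_0\|_\cH\le\e^{1/4}\|v\|_\cH$. Moreover $T'>T_0$, and $v$ is negligible in $H^2$ on $[t_1,T_0]$.
\end{lem}
\begin{proof}
Subtracting the static field equation from \eqref{E} gives
\begin{equation}\label{vfield}
v=\cG\Big[\int b(f-f^s)\,dp\,d\ell+O(\e)(|v|+|v'|)\Big].
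\end{equation}
By Duhamel's formula, $f-f^a=-\int_{t_1}^tU(t-\tau)\{f,\varphi\}d\tau$. Along characteristics, $f-f^a$ changes at the rate $|\{f^a,\varphi\}|\ls\e T^{-2}$. Hence $|f-f^s-f^w|\ls\e/T$. Also $\|\varphi-a\cdot v\|_{H^1}\ls T^{-3}\|v\|_{H^1}$.

By \eqref{ibp} and \eqref{avg}, a term $\{H,\phi\}$ in the Duhamel integral contributes at most $CT^{3/2}\|H\|_{L^\infty}\|\phi\|_{L^2H^1}$ to $v$ in $\cH$. So we may replace $\{f,\varphi\}$ by $\{f^s+f^w,a\cdot v\}$, with an error $O(\e T^{1/2}\|v\|_\cH)$. The term with $f^s$ obeys the same bound, by Lemma~\ref{lem:echo}(3). This proves the first claim.

Apply Lemma~\ref{lem:echo}(1) with $\omega=C(\e_2\nu^{-2})^{1/2}$. Since $\omega\sqrt T\ls l_0\nu^{-3/2}\le\nu^{-2}$, the norm of $v$ in $\cH$ on any initial interval is at most $Ce^{C\nu^{-2}}$ times that of $\sigma$. It is therefore negligible up to time $\min(T',T_0)$. On that interval the $L^2$ transport estimate gives $\|f-f^a\|_{L^2}\ls\e T\int\|v\|_{H^1}dt$. By \eqref{vfield}, $\|v\|_{H^2}$ is negligible there too. Hence $T'>T_0$.
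\end{proof}

We will prove that $T'<T$. Then $\|v(T')\|_{C^1}=T^{-3}$, while $v(T_0)$ is negligible. At some time in $[T_0,T']$ we must have
\[
\|\rd_tu\|_{C^1}\ge\frac{T^{-3}}{2(T-T_0)}\gg T^{-4},
\]
and Theorem~\ref{thm:echo} follows. So suppose from now on that $T'=T$.

\subsection{The echo chain}
Let $\|\cdot\|_\gamma$ be the $L^2$ norm on $[T_0,T]$ of a function multiplied by $e^{-\gamma(t-T_0)}$, where
\[
\gamma=(2+1/q)\,l_0/T_0 .
\]
For functions of $(t,R)$ we use the $H^1$ norm in $R$. Throughout $l=k+1$, unless stated otherwise. Define
\begin{gather*}
\cD_ly(t)=\kappa\int_{T_0}^Tkl\,(t-\tau)\,\check\chi_\nu(kt-l\tau)\,y(\tau)\,d\tau,\qquad
\pi_{l_0}(t)=\eta\check\chi(\nu'l_0(t-T_1)),\\
\xi_k=\cD_l\big[e^{il\Om_*\tau}\cA_lv\big]+1_{k=l_0}\pi_{l_0}\quad(1\le k<l_1),\qquad\xi_{l_1}=0 .
\end{gather*}
The functions $\xi_k$ are defined for all real $t$, and their Fourier transforms are supported in $[-l_1\nu,l_1\nu]$. Put $\mathsf n=\|\pi_{l_0}\|_{L^2}$, so that $\mathsf n\ge\eta$.

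\step1{Freezing the orbit} We claim that on $[T_0,T]$
\begin{equation}\label{model}
v=2\operatorname{Re}\sum_{1\le k<l_1}e_k\,e^{-ik\Om_*t}\xi_k+\cR,\qquad\|\cR\|_\gamma\ls l_0^{-4}(\|v\|_\gamma+\mathsf n).
\end{equation}
By Lemma~\ref{lem:echo}(4), up to a causal error $O(\e^{1/4})$, the form $Q$ defining $\cK$ is
\[
-\pi\e_2\sum_{|k-l|=1}kl\iint_{\tau<t}(t-\tau)\int F_1\Om_E\,e^{-i(kt-l\tau)\Om}\,\cA_l(I)v(\tau)\,\cB_k(I)\psi(t)\,dI\,d\tau\,dt,
\]
where $k$ and $l$ range over all nonzero integers. Decompose $\{\tau<t\}$ into dyadic squares as in Lemma~\ref{lem:echo}, now of all sizes $d>0$. Consider one square and one pair $(k,l)$. Let $\mathfrak a$ bound the norm of $\cA_l(I)\otimes\cB_k(I)$.

Write $t-\tau=(t-t_0)-(\tau-t_0)$. The two time integrals are then Fourier transforms evaluated at $l\Om$ and $-k\Om$. By Cauchy--Schwarz in $\Om$, the term is at most $C\kappa d|l|\mathfrak a$ times the $L^2$ norms of these transforms on windows of width $O(\nu|l|)$ about $l\Om_*$ and $-k\Om_*$.

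For $|l|>l_1$ we have $\mathfrak a\ls l^{-2}$. A given frequency $\varpi$ lies in $O(1+\nu|\varpi|)$ windows, all with $|l|\sim|\varpi|$. So these terms have total norm $O(\kappa T(l_1^{-1}+\nu))$. For $|l|\le l_1$, replace $I$ by $I_*$ in $\cA_l$ and $\cB_k$. The difference has $\mathfrak a\ls\nu^{1/2}$, hence total norm $O(\kappa Tl_1^2\nu^{1/2})$. Since $\kappa T\sim l_0^2$, both errors are $O(l_0^{-4})$, and they are causal.

The integral over $I$ is now given by \eqref{norml}. Times $\tau<T_0$ contribute negligibly, by Lemma~\ref{lem:volterra}. Terms with $|k|>|l|$ are negligible, because $|kt-l\tau|\ge T_0$ in them. For the same reason we may drop the restriction $\tau<t$ when $|l|=|k|+1$. This produces the operators $\cD_l$ and their conjugates.

Similarly, replace $I$ by $I_*$ in $\cB_{l_0}(I)$ in the seed. By \eqref{norml} this produces $\pi_{l_0}$. By Plancherel's theorem in $t$, the error is $O(\nu'^{1/2}\mathsf n)$. This proves \eqref{model}.

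\step2{A scalar recursion} Insert \eqref{model} into the definition of $\xi_k(t)$, for $t\in[T_0,T]$. This gives integrals involving $\xi_{k'}$, where we put $\xi_{-k'}=\overline{\xi_{k'}}$. In them we may extend the $\tau$-integral to $\mathbb R$. Indeed, the kernel is negligible for $\tau>T$, and $\xi_{k'}(\tau)$ is negligible for $\tau<T_0$.

A term with $k'\ne l$ then vanishes. It is the integral of $e^{i(l-k')\Om_*\tau}$ against a function with spectrum in $[-2l_1\nu,2l_1\nu]$, and $2l_1\nu<\Om_*$. Hence, up to negligible errors,
\begin{equation}\label{rec}
\xi_k=\fg_l\cD_l\xi_l+1_{k=l_0}\pi_{l_0}+\cD_l\big[e^{il\Om_*\tau}\cA_l\cR\big].
\end{equation}

\step3{No chain grows faster than $e^{\gamma t}$} The kernel of $\cD_l$ is negligible unless $|kt-l\tau|\le T^{1/2}$. In that region $k(t-\tau)=\tau+O(T^{1/2})$ and $t-\tau\ge T_0/l$. Since $\check\chi_\nu\ge0$ has integral one, Schur's test gives, up to a negligible error,
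\[
\|\cD_l\|_\gamma\le\kappa(T+T^{1/2})(l/k)^{1/2}e^{-\gamma T_0/l}\ls l_0^2 .
\]
Put $y=l_0/l$. By Lemma~\ref{lem:coupling} and the choice of $T_0$,
\[
|\fg_l|\,\|\cD_l\|_\gamma\le(1+Cq^{-2})(1+Cy/l_0)\,y^2e^{2-(2+1/q)y}.
\]
Use $1+Cy/l_0\le e^{y/2q}$ and maximize over $y>0$. This gives
\begin{equation}\label{gain}
|\fg_l|\,\|\cD_l\|_\gamma\le(1+Cq^{-2})\Big(1+\frac1{4q}\Big)^{-2}\le1-\frac1{4q}.
\end{equation}
Now sum \eqref{rec} over $k$, using $\|\cA_l\|\ls1/l$. We get $\sum_k\|\xi_k\|_\gamma\ls q(\mathsf n+l_0^2\log l_1\,\|\cR\|_\gamma)$. Combining this with \eqref{model} and absorbing small terms,
\begin{equation}\label{upper}
\|v\|_\gamma\ls q\,\mathsf n,\qquad\|\cR\|_\gamma\ls q\,l_0^{-4}\mathsf n .
\end{equation}

\step4{The seeded chain attains this rate} Put $\pi_k=0$ for $k>l_0$. For $l_0-q\le k<l_0$ define
\[
\pi_k(t)=\eta_k\check\chi(\nu'(kt-l_0T_1)),\qquad\eta_{l_0}=\eta,\qquad\eta_k=\eta_l\,\fg_l\,\kappa\,l_0T_1/l .
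\]
Up to negligible tails, $\pi_k$ is supported within $T^{2/3}$ of the time $l_0T_1/k\in[T_0,T]$. There the weight is comparable to $e^{-2(l_0-k)}$. Also $|\eta_k/\eta_l|=e^2(1+O(q^{-2}))$. Hence $\|\pi_k\|_\gamma\sim\mathsf n$ for $l_0-q\le k\le l_0$.

In $\cD_l\pi_l$ we have $k(t-\tau)=l_0T_1/l+O(T^{2/3})$, up to negligible terms. Convolution with $\check\chi_\nu$ multiplies the Fourier transform of $\check\chi(\nu'\cdot)$ by $1+O(\nu'/\nu)$. Therefore
\[
\|\fg_l\cD_l\pi_l-\pi_k\|_\gamma\ls T^{-1/4}\mathsf n,\qquad l_0-q\le k<l_0 .
\]
Subtract this from \eqref{rec} and use \eqref{gain} and \eqref{upper}. For all $k\ge l_0-q$,
\[
\|\xi_k-\pi_k\|_\gamma\le\Big(1-\frac1{4q}\Big)\|\xi_{k+1}-\pi_{k+1}\|_\gamma+Cq\,l_0^{-3}\mathsf n .
\]
Hence $\|\xi_k-\pi_k\|_\gamma\ls q^2l_0^{-3}\mathsf n=o(\mathsf n)$.

Take $k=l_0-q$. Near the pulse $\pi_k$ the weight is comparable to $e^{-2q}$, so
\[
\|\xi_k\|_{L^2([T_0,T])}\gtrsim e^{2q}\mathsf n\ge e^q .
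\]
But $\|v\|_{C^1}\le T^{-3}$ gives $|\xi_k|\ls l_0^2T^{-3}$ on $[T_0,T]$, directly from the definition of $\xi_k$. This contradiction shows that $T'<T$, and completes the proof of Theorem~\ref{thm:echo}.\qed

\end{document}
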